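\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newtheorem{thm}{Theorem}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\pa}{\partial}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Rem}{\mathcal{R}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\app}{\mathrm{app}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dv}{div}

\title{Continuation of the Prandtl equation beyond separation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that solutions of the viscous 2D Prandtl equation can be continued beyond unsteady separation. For a constant outer flow and large Gevrey $2$ data with non-degenerate critical points, we solve the Lagrangian equation of van Dommelen and Shen on time intervals that may contain any number of separation times. This gives an Eulerian solution that is classical at every finite height. After a generic singularity at time $T_*$, the matching condition holds away from one moving vertical line, and an amount of fluid of order $(t-T_*)^{5/4}$ has left the layer.
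\end{abstract}

\section{Introduction}

This paper concerns the 2D Prandtl equation
\begin{equation}\label{P}
\pa_tu^P+u^P\pa_xu^P+v^P\pa_yu^P=\nu\pa_y^2u^P,\qquad \pa_xu^P+\pa_yv^P=0,\qquad u^P|_{y=0}=v^P|_{y=0}=0,
\end{equation}
in $\Omega=\T\times\R_+$, with initial data $u_0$ and the matching condition
\begin{equation}\label{match}
\lim_{y\to+\infty}u^P=U^E.
\end{equation}
The outer velocity $U^E$ is constant here. We take $\nu$ small, which amounts to taking large data: $\nu^{-1}u^P(t/\nu)$ solves the equation with unit viscosity and data $\nu^{-1}u_0$.

The local theory is well developed. Monotone data were treated by Oleinik, see \cite{OS}, and analytic data by Sammartino and Caflisch \cite{SC}. Near a non-degenerate critical point of the profile, tangential frequencies $k$ may grow at rate $\sqrt k$ \cite{GVD}, so that the natural framework is Gevrey class $2$. Dietert and G\'erard-Varet \cite{DGV} proved local well-posedness in this class for general data. See \cite{LMY} for the 3D case.

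These solutions need not be global. Van Dommelen and Shen \cite{VS} discovered numerically a singularity at which fluid is ejected to $y=+\infty$, and which is now the accepted description of unsteady separation. They worked in Lagrangian variables. If $x(t,\xi,\eta)$ and $u(t,\xi,\eta)$ are the tangential position and velocity of the particle that starts at $(\xi,\eta)$, then
\begin{equation}\label{Lag}
\begin{gathered}
\pa_tx=u,\qquad \pa_tu=\nu Y^2u,\qquad Y=\pa_\xi x\,\pa_\eta-\pa_\eta x\,\pa_\xi,\\
(x,u)|_{t=0}=(\xi,u_0),\qquad u|_{\eta=0}=0.
\end{gathered}
\end{equation}
The height $y$ does not appear. It is recovered afterwards from $Yy=1$, and separation occurs when $x(t,\cdot)$ acquires a critical point, so that $Y$ vanishes. The formal theory of separation \cite{VC,CVL} rests on the hypothesis that the solution of \eqref{Lag} stays regular at that moment.

On the rigorous side, E and Engquist \cite{EE} and Kukavica, Vicol and Wang \cite{KVW} proved blow-up for symmetric flows, by studying the trace of $\pa_xu^P$ on the axis. This trace was described precisely by Collot, Ghoul, Ibrahim and Masmoudi \cite{CGIM}. The closest work to ours is that of Collot, Ghoul and Masmoudi \cite{CGM}. They showed that the van Dommelen--Shen singularity is generic for the inviscid equation, and announced a study of the viscous case. When $\nu=0$, the regularity hypothesis is automatic, since $x=\xi+tu_0$.

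All these results stop at the first singular time. If the singularity comes only from the change of variables, one should be able to integrate \eqref{Lag} across it. For $\nu>0$ this is far from clear: past a generic singularity the diffusion acts along a vector field with a hyperbolic zero, while the instability of \cite{GVD} leaves no room to lose Gevrey regularity. We prove that the integration can nevertheless be continued, and we describe the resulting flow.

\section{Result}

Throughout, $u_0$ vanishes near $y=0$, equals $U^E$ for large $y$, and is of Gevrey class $2$: for some $A>0$, $|\pa^\alpha u_0|\le A^{|\alpha|+1}(\alpha!)^2$ for all $\alpha$.

\begin{thm}\label{main}
Let $T>0$ and $k\ge6$. Assume that
\begin{equation}\tag{H}\label{H}
\pa_y^2u_0\ne0\quad\text{at every point where}\quad \pa_yu_0=0\ \text{ and }\ T\pa_xu_0\le-1.
\end{equation}
There exist $\nu_0,C>0$ such that for $0<\nu\le\nu_0$, system \eqref{Lag} has a solution of class $C^k$ on $[0,T]\times\overline\Omega$, with
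\begin{equation}\label{close}
|\pa^\alpha(x-\xi-tu_0)|+|\pa^\alpha(u-u_0)|\le C\nu e^{-\eta},\qquad|\alpha|\le k.
\end{equation}
It yields a classical solution of \eqref{P} with data $u_0$ on all of $[0,T]\times\overline\Omega$. For each $t$, condition \eqref{match} holds for all $x$ outside a compact set of measure zero.
\end{thm}

The second theorem describes the first singularity and its aftermath. We assume that the minimum of $\pa_xu_0$ over $\{\pa_yu_0=0\}$ is negative, equal to $-1/T_0$, and attained at a single point $z_0=(x_0,y_0)$. We also assume that $\pa_y^2u_0(z_0)\neq0$, and that the restriction $\bar u(x)$ of $u_0$ to the curve $\{\pa_yu_0=0\}$ through $z_0$ satisfies $\bar u'''(x_0)>0$.

\begin{thm}\label{after}
Under these assumptions, \eqref{H} holds for $T>T_0$ close to $T_0$. For such $T$ and small $\nu$, there is $T_*=T_0+O(\nu)$ such that the solution of Theorem \ref{main} has the following properties.
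\begin{enumerate}
\item[(i)] For $t<T_*$, condition \eqref{match} holds for all $x$. As $t\uparrow T_*$, a particle is sent to $y=+\infty$, and $\|\pa_xu^P(t)\|_\infty\ge c/(T_*-t)$ for some $c>0$.
\item[(ii)] There is a $C^1$ curve $x_s(t)$, $T_*<t\le T$, such that \eqref{match} holds for all $x\ne x_s(t)$, while $u^P(t,x_s(t),y)\to x_s'(t)$ as $y\to+\infty$.
\item[(iii)] For fixed $t\in(T_*,T]$, as $x\to x_s(t)^\pm$,
\[
\int_0^\infty(U^E-u^P)\,\dd y=n_\pm\,\frac{U^E-x_s'(t)}{\lambda(t)}\,\log\frac1{|x-x_s(t)|}+O(1),\qquad\{n_+,n_-\}=\{1,2\}.
\]
Here $\lambda(t)\sim c_1(t-T_*)^{1/4}$ as $t\downarrow T_*$, with $c_1>0$.
\item[(iv)] The particles that are no longer at finite height at time $t$ fill an area equivalent to $c_2(t-T_*)^{5/4}$ as $t\downarrow T_*$, with $c_2>0$.
\end{enumerate}
\end{thm}

\textbf{Remarks.}
\begin{itemize}
\item The point of both theorems is the existence of the solution \emph{after} separation. No symmetry is assumed, and $T$ need not be close to a singular time in Theorem \ref{main}. For example, let $u_0=f(x)\psi(y)$, where $f>0$ and $\psi\ge0$ is a bump whose only critical point in $\{\psi>0\}$ is a non-degenerate maximum. Then \eqref{H} holds for every $T$. With $f=2+\sin x$, Theorem \ref{after} also applies.
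\item The index $2$ enters the proof twice. It must be at most $2$ to close the nonlinear estimates, and at least $2$ for our treatment of the zeros of $Y$.
\item These are existence results, and we do not address uniqueness. Nor do we claim that the continued solution approximates Navier--Stokes flows.
\end{itemize}

\textbf{Outline of the strategy.}
The first difficulty is the loss of derivatives. We remove most of it by using as coordinates two labels that are transported \emph{and diffused} by the flow, as Constantin \cite{Con} did for the Navier--Stokes equations. If $L$ is the transport-diffusion operator and $B$ is the vector of components of $Y$, the system becomes schematically $LB=p$, $Lp=\nu\nabla B$. One derivative is lost for two integrations in time, which is admissible in Gevrey class $2$. This is the gain that \cite{DGV} obtains in Eulerian variables, through an auxiliary function solving a transport-diffusion equation.

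The second difficulty is to propagate Gevrey regularity by $\pa_t-\nu Y^2$. For the fixed saddle $Y=\xi\pa_\xi-\eta\pa_\eta$ this is impossible, because $Y^2\xi^j=j^2\xi^j$: derivatives of order $j$ grow like $e^{\nu tj^2}$. In our problem, however, the saddle moves through the fluid. More precisely, \eqref{H} says that $\pa_t$, $Y$, $[\pa_t,Y]$ and $[Y,[\pa_t,Y]]$ span the tangent space where $Y$ vanishes, a bracket condition in the sense of H\"ormander \cite{Hor}. We use it to build a \emph{space-time} metric that is invariant under $Y$, up to terms in the directions $Y$ and $\pa_t$. When derivatives are measured in this metric, the dangerous commutators fall on $Yf$ and $\pa_tf$, which the equation controls. The idea of correcting derivatives so that commutators fall in the elliptic directions is familiar from Tartakoff's work on analytic hypoellipticity \cite{Tar}.

Section \ref{s:pre} introduces the new system, the metric and the norms. Section \ref{s:lin} contains the main estimate, for the scalar equation $Lf=F$. The nonlinear iteration is carried out in Section \ref{s:non}. The two theorems are proved in Sections \ref{s:ex} and \ref{s:after}.

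\section{Preliminaries}\label{s:pre}

\subsection{The system in diffusing labels}

We use coordinates $(a,b)\in\Omega$, with $\nabla=(\pa_a,\pa_b)$ and $p^\perp=(-p_2,p_1)$. Given $B=(B^1,B^2)$, set
\[
Y=B\cdot\nabla,\qquad D=\pa_t+\nu(YB)\cdot\nabla,\qquad L=D-\nu Y^2=\pa_t-\nu\,B\otimes B:\nabla^2.
\]
We look for $W=(B,m,p,u)$ solving
\begin{equation}\label{S}
LB=mp^\perp,\qquad Lm=-2\nu m\det\nabla B,\qquad Lp_i=2\nu\,\pa_iB\cdot Yp,\qquad Lu=0.
\end{equation}
We abbreviate this as $LW=\Phi(W)$. The initial and boundary conditions are
\begin{equation}\label{BC}
W|_{t=0}=((0,1),1,\nabla u_0,u_0),\qquad B^1=p_1=u=\pa_bB^2=\pa_bm=\pa_bp_2=0\ \text{ at }b=0.
\end{equation}
Note that $YB^2=0$ at the wall, so that $D$ is tangent to it. For $\nu=0$ the solution is
\[
W_0=(B_0,1,\nabla u_0,u_0),\qquad B_0=(0,1)+t\nabla^\perp u_0.
\]

\begin{lemma}\label{l:red}
Let $W$ solve \eqref{S}--\eqref{BC}, with $|\pa^\alpha(W-W_0)|\le C\nu e^{-b}$ for $|\alpha|\le k+3$. If $\nu$ is small, then \eqref{Lag} has a solution satisfying \eqref{close}.
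\end{lemma}

\begin{proof}
Differentiating $Lu=0$, we see that $\nabla u$ solves the same linear system as $p$. It has the same initial and boundary data, because $Lu=0$ reduces to $\pa_b^2u=0$ at the wall. An $L^2$ estimate gives $p=\nabla u$.

Let $\dv$ be the divergence for the volume form $m^{-1}\dd t\wedge\dd a\wedge\dd b$, and let $\theta=\dv Y=\nabla\cdot B-Y\log m$. The identity $\nabla\cdot(YB)=Y(\nabla\cdot B)+(\nabla\cdot B)^2-2\det\nabla B$ and the equation for $m$ give
\[
\dv D=\nu(Y\theta+c\theta),\qquad c=\nabla\cdot B+Y\log m.
\]
The field $[D,Y]=(LB)\cdot\nabla=m\nabla^\perp u\cdot\nabla$ is divergence-free, so $D\theta=Y\dv D$. Hence $L\theta=\nu Y(c\theta)$. By \eqref{BC}, $\theta$ vanishes at $t=0$ and at $b=0$. Thus $\theta=0$ and $\dv D=0$.

Let $(\xi,\eta)$ be the coordinates that are constant along $D$ and equal to $(a,b)$ at $t=0$. In these coordinates,
\[
D=\pa_t,\qquad m^{-1}\dd a\wedge\dd b=\dd\xi\wedge\dd\eta,\qquad [\pa_t,Y]=\pa_\xi u\,\pa_\eta-\pa_\eta u\,\pa_\xi.
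\]
As $Y=\pa_\eta$ at $t=0$, the field $Y$ is the one in \eqref{Lag}, with $x=\xi+\int_0^tu$. The equation $Lu=0$ becomes $\pa_tu=\nu Y^2u$. Finally, \eqref{close} holds because $\nu YB$ is $O(\nu e^{-b})$ together with its derivatives.
\end{proof}

Put $\mu=\sqrt{\nu t}$, and let $N$ be a large integer. We insert $W^\app=\sum_{n=0}^N\nu^nW_n$ in \eqref{S} and cancel the powers of $\nu$ up to $\nu^N$. At order $n\ge1$, this determines the components $(m,p,u)$ of $W_n$, and then the component $B$, by integration from zero initial data. By induction, $W_n$ is a polynomial in $t$ and in the derivatives of $u_0$, is divisible by $t^n$, and is supported in $\operatorname{supp}\nabla u_0$. The residual is a finite sum of such polynomials multiplied by $\nu^nt^{n-1}$, with $n\ge N+1$.

Fix $b_0>0$ such that $u_0=0$ for $b\le2b_0$. In that region, $W^\app=((0,1),1,0,0)$. We denote by $\Sc$ the space of smooth functions $f$ on $[0,T]\times\overline\Omega$ such that
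\begin{itemize}
\item $e^b\pa^\alpha f\in L^\infty(0,T;L^2(\Omega))$ for all $\alpha$;
\item $\pa_t^lf|_{t=0}$ vanishes for $b\le b_0$ for all $l$, and vanishes identically for $l<N$.
\end{itemize}
The residual of $W^\app$ belongs to $\Sc$.

\subsection{An adapted metric}

Let $\varphi(b)=1-e^{-b}$, and introduce the commuting fields
\[
e_0=t\pa_t,\qquad e_1=\pa_a,\qquad e_2=\varphi\pa_b.
\]
They are the coordinate fields of $(\sigma,a,s)=(\log t,a,\log(e^b-1))$. Components of tensors always refer to these coordinates. We write $E^jf$ for the symmetric tensor of $j$-th derivatives of $f$ in $(\sigma,a,s)$, and use a dot for the symmetric product of tensors. Set
\[
\sY=\mu Y,\qquad \sD=tD=e_0+\mu^2(YB)\cdot\nabla,\qquad\text{so that}\qquad tL=\sD-\sY^2.
\]
A metric $g$ will be a positive quadratic form on covectors, that is, a sum of symmetric products of vector fields. Its Lie derivative along $Y$ is denoted by $\Lie_Yg$.

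\begin{lemma}\label{l:metric}
There exist $\epsilon_0,C>0$, depending only on $u_0$ and $T$, with the following property. To each $\nu\le\epsilon_0$ and each smooth $B$ with
\begin{equation}\label{low}
\sum_{l\le8,\ i\le1}|E^l\pa_b^i(B-B_0)|\le\epsilon_0te^{-b},
\end{equation}
one can associate a metric $g=g[B]$ such that $C^{-1}\le g\le C$, $|e_0g|\le Ct$, $|\nabla g|\le C$, and
\begin{equation}\label{Lie}
\Lie_{\sY}g=P\cdot\sY+\mu P'\cdot\sD.
\end{equation}
The fields $P$, $P'$ and the first derivatives of $P'$ are bounded by $C$, and $P'$ is supported in a fixed compact subset of $\{t>0,\,b>0\}$. Moreover,
\begin{equation}\label{Lip}
|g[B]-g[B']|\le C\sum_{l\le8}\sup e^b|E^l(B-B')|.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: a metric that works away from a compact set.}
By \eqref{H}, the compact set $\{T\pa_au_0\le-1\}$ has a neighbourhood $O\Subset\{b>0\}$ on whose closure $(\pa_bu_0,\pa_b^2u_0)\ne0$. Since $B_0^2=1+t\pa_au_0$, we can fix a smooth $\chi\ge0$, compactly supported in $(0,T]\times O$, such that $B^2+\chi$ is bounded below by a positive constant.

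Let $\tilde Y=Y+\chi\pa_b$, and let $X$ solve $\tilde YX=0$ with $X=a$ at $b=0$. The characteristics are given by $\dd a/\dd b=\gamma$, where $\gamma=B^1/(B^2+\chi)$ and its $E$-derivatives are $O(te^{-b})$. By Gronwall's lemma, $\pa_aX$ is bounded above and below by positive constants, and the $E$-derivatives of $X-a$ up to order $8$ are $O(t)$. Define
\[
V_1=\frac{e_1}{\pa_aX},\qquad V_0=e_0-(e_0X)V_1,\qquad V_2=e_2+\varphi\gamma e_1,\qquad g_0=V_0^2+V_1^2+V_2^2.
\]
In the coordinates $(\sigma,X,b)$ we have $V_0=\pa_\sigma$, $V_1=\pa_X$, $V_2=\varphi\pa_b$ and $\tilde Y=(B^2+\chi)\pa_b$. Each $[\tilde Y,V_i]$ is therefore a bounded multiple of $\tilde Y$. It follows that
\[
\Lie_Yg_0=P_0\cdot Y+R,
\]
with $P_0$ bounded and $R$ supported in $\operatorname{supp}\chi$. The metric $g_0$ satisfies the three bounds required of $g$.

\emph{Step 2: removal of $R$.}
Let $Z=[\sD,Y]$ and $Z_1=[Y,Z]$. When $B=B_0$ and $\nu=0$,
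\[
\sD=t\pa_t,\qquad Y-Z=\pa_b,\qquad Z=t\nabla^\perp u_0\cdot\nabla,\qquad Z_1=t\nabla^\perp\pa_bu_0\cdot\nabla.
\]
These fields span the tangent space on $\operatorname{supp}\chi$. So do $\sD,Y,Z,Z_1$ for small $\epsilon_0$. Expressing the $e_i$ in terms of these four fields, say with the Moore--Penrose inverse, we obtain
\[
R=cZ_1^2+Z\cdot P_1+Y\cdot P_2+\sD\cdot P_3,
\]
with coefficients supported in $\operatorname{supp}\chi$.

Fix cut-off functions $\chi_1,\chi_2$, compactly supported in $\{t>0,\,b>0\}$, with $\chi_1=1$ on $\operatorname{supp}\chi$ and $\chi_2=1$ on $\operatorname{supp}\chi_1$. For a large constant $\lambda_1$, the form
\[
g_1=g_0-cZ\cdot Z_1+\lambda_1(\chi_1Z)^2
\]
satisfies $g_1\ge\frac34g_0$. Since $\Lie_Y(cZ\cdot Z_1)=cZ_1^2+Z\cdot[Y,cZ_1]$, we have
\[
\Lie_Yg_1=(P_0+P_2)\cdot Y+P_3\cdot\sD+Z\cdot P_4,
\]
with $P_4$ supported in $\operatorname{supp}\chi_1$. Now $\Lie_Y(\sD\cdot P_4)=-Z\cdot P_4+\sD\cdot[Y,P_4]$, and $\Lie_Y(\chi_2\sD)^2$ is a multiple of $\sD$. We therefore set
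\[
g=g_1+\sD\cdot P_4+\lambda_2(\chi_2\sD)^2,
\]
with $\lambda_2$ so large that $g\ge\frac12g_0$. Then $\Lie_Yg=(P_0+P_2)\cdot Y+P'\cdot\sD$. Replacing $Y$ by $\mu Y$ only adds a bounded field times $\sY$, since $e_0\mu=\mu/2$. This proves \eqref{Lie}.

The metric is a smooth function of the derivatives of $B$ and $X$ up to order $4$, and $P'$ involves one more derivative. The remaining bounds follow, and \eqref{Lip} follows from Gronwall's lemma for the characteristics.
\end{proof}

\subsection{Gevrey norms}

The parameters are chosen in the following order: $\rho_0$ small, $\beta$ large, $N$ large, $\nu$ small. In this section and the next, $C$ depends only on $u_0$ and $T$. The constants $C_\beta$, and those implied by $\lesssim$, may also depend on $\rho_0$ and $\beta$, but not on $N$ or $\nu$.

Let $g=g[B]$, and let
\[
\rho(t)=\rho(0)e^{-\beta t},\qquad e^{-4}\rho_0\le\rho(0)\le\rho_0,\qquad M_j=\frac{\rho^{j+1}}{(j!)^2}.
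\]
For a sequence $H=(H_j)_{j\ge0}$ of symmetric $j$-tensors we define, at fixed time,
\[
\|H\|_r^2=\sum_j(j+1)^{2r}\int_\Omega|H_j|_g^2\,e^{2b}\,\dd a\,\dd b,
\]
with scalar product $\ip{\cdot}{\cdot}_r$. For a function $f$ we set $\J f=(M_jE^jf)_j$ and $\|f\|_r=\|\J f\|_r$. These norms include time derivatives. All indices $r$ below lie in $[-6,6]$. Vector fields act on tensors componentwise, and $\Lambda$ denotes multiplication by $j+1$.

Coefficients are measured by the pointwise quantities
\[
|c|_*=\sup_j\,(j+1)^{10}\frac{\rho^j}{(j!)^2}|E^jc|_g,\qquad \NN(c)=\sum_{l\le8,\ i\le2}|E^l\pa_b^ic|_*,
\]
where the sum runs over all components of $E^l$. We take $\rho_0$ so small that $\NN(W_0)\le C$, and that $|c|_*$ is bounded for every polynomial $c$ in the derivatives of $u_0$. Then $\NN(W^\app)\le C$ for small $\nu$. As $\varphi=(1+e^{-s})^{-1}$, we also have $|\varphi^{\pm1}|_*\le C\varphi^{\pm1}$. Likewise $|\mu^l|_*\le C\mu^l$ for $|l|\le4$.

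We call $B$ \emph{admissible} if $B-B^\app\in\Sc$, if $B$ satisfies \eqref{BC} and \eqref{low}, and if $\NN(B-B^\app)\le\mu^2e^{-b}$. From now on $B$ is admissible.

\begin{lemma}\label{l:calc}
We have $|cc'|_*\le C|c|_*|c'|_*$, $\|cf\|_r\le C\sup_\Omega|c|_*\,\|f\|_r$, and
\begin{equation}\label{der}
\|e_if\|_{r-2}\le C\rho^{-1}\|f\|_r,\qquad \mu\|\nabla f\|_{r-2}\le C\|\sY f\|_{r-2}+C\mu\rho^{-1}\|f\|_r.
\end{equation}
Let $\Gamma=\sum_n\Gamma^ne_n$ be either $\sY$, with $l=1$, or $\sD-e_0$, with $l=2$. In the Leibniz formula
\begin{equation}\label{Leib}
M_jE^j(\Gamma f)=M_j\sum_{i=0}^j\sum_n\binom ji E^i\Gamma^n\cdot E^{j-i}e_nf,
\end{equation}
the terms with $i\ge i_0$, for $i_0\in\{1,2\}$, contribute at most $C\rho\mu^l\|\nabla f\|_{r-i_0}$ in the norm $\|\cdot\|_r$.
\end{lemma}

\begin{proof}
We have $|H\cdot H'|_g\le|H|_g|H'|_g$ and
\[
M_j\binom ji=\binom ji^{-1}\frac{\rho^i}{(i!)^2}M_{j-i}.
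\]
The product estimates follow, using Young's inequality for sequences. They hold pointwise, before integration over $\Omega$.

The first bound in \eqref{der} comes from $M_j=\rho^{-1}(j+1)^2M_{j+1}$. For the second, write $\pa_b=\varphi^{-1}e_2$ for $b\ge b_0$, and $\pa_b=(Y-B^1e_1)/B^2$ for $b\le b_0$. In the latter region $|1/B^2|_*\le C$, by a Neumann series.

In \eqref{Leib}, for $i\ge1$, we have $\rho^i(i!)^{-2}|E^i\Gamma^n|_g\le C\rho\mu^l(i+1)^{-10}$, with an extra factor $\varphi^{-1}$ when $n=2$. This factor is compensated by $e_2f=\varphi\pa_bf$. We conclude by Young's inequality and the bound
\[
\binom ji^{-1}\le C\Big(\frac{i+1}{j+1}\Big)^{i_0},\qquad i_0\le i\le j.\qedhere
\]
\end{proof}

Since $e_0M_j=-\beta t(j+1)M_j$, the lemma gives
\begin{equation}\label{JD}
\|\J\sD f-(\sD+\beta t\Lambda)\J f\|_r\le C\rho\mu^2\|\nabla f\|_{r-1}.
\end{equation}
The corresponding statement for $\sY$ is where the metric is used.

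\begin{lemma}\label{l:star}
There is a decomposition
\begin{equation}\label{star}
\J\sY f=\sY_\sharp\J f+\mu S\J\sD f+\Rem f
\end{equation}
with the following properties. First, $(SH)_0=0$ and $(SH)_j=(\rho/j)\,\vartheta\cdot H_{j-1}$, where the covector $\vartheta$ has the same support as $P'$ and is bounded together with its first derivatives. Second,
\begin{equation}\label{SR}
\|SH\|_r\le C\rho\|H\|_{r-1},\qquad\|\Rem f\|_r\le C\rho\|\sY f\|_{r-1}+C\mu\|f\|_r.
\end{equation}
Third, if $f$ or $f'$ vanishes at $b=0$, then
\begin{equation}\label{skew}
|\ip{\sY_\sharp\J f}{\J f'}_r+\ip{\J f}{\sY_\sharp\J f'}_r|\le C\mu\|f\|_r\|f'\|_r.
\end{equation}
\end{lemma}

\begin{proof}
Write $\sY=\sum_n\sY^ne_n$, and let $A\zeta=\sum_n\zeta_nE\sY^n$ for a covector $\zeta$. Then
\[
(\Lie_\sY g)(\zeta,\zeta)=(\sY g)(\zeta,\zeta)-2g(\zeta,A\zeta).
\]
Let $\alpha$ and $\vartheta$ be the covectors that correspond to $-P/2$ and $-P'/2$ through $g$, and define
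\[
A_\sharp\zeta=A\zeta-\zeta(\sY)\,\alpha-\mu\,\zeta(\sD)\,\vartheta.
\]
By \eqref{Lie}, $2g(\zeta,A_\sharp\zeta)=(\sY g)(\zeta,\zeta)$. Extend $A_\sharp$ to tensors as a derivation, and set $\sY_\sharp=\sY+A_\sharp$. Then
\[
\sY\ip{H_j}{H'_j}_g=\ip{\sY_\sharp H_j}{H'_j}_g+\ip{H_j}{\sY_\sharp H'_j}_g.
\]
Integration gives \eqref{skew}. There is no boundary term, because the $e_i$ are tangent to the wall.

In \eqref{Leib} with $\Gamma=\sY$, the term $i=1$ is $A$ acting as a derivation on $M_jE^jf$. Since $jM_j=(\rho/j)M_{j-1}$, the terms $i=0$ and $i=1$ add up to
\[
(\sY_\sharp\J f)_j+\frac\rho jM_{j-1}\big(\alpha\cdot\sY E^{j-1}f+\mu\,\vartheta\cdot\sD E^{j-1}f\big).
\]
We replace $\sY E^{j-1}f$ by $E^{j-1}\sY f$, and $\sD E^{j-1}f$ by $E^{j-1}\sD f$. By Lemma \ref{l:calc}, the resulting errors and the terms $i\ge2$ are bounded by $C\rho\mu\|\nabla f\|_{r-2}$. We put them in $\Rem f$, along with the term containing $\alpha$. Then \eqref{SR} follows from \eqref{der}.
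\end{proof}

\section{Linear estimates}\label{s:lin}

We introduce the space-time norms
\begin{align*}
\tn f_r^2&=\int_0^T\Big(\|f\|_r^2+t\|f\|_{r+\frac12}^2+\|\sY f\|_r^2+\|\sY^2f\|_{r-1}^2\Big)\mu^{-2N}\,\frac{\dd t}t,\\
[F]_r^2&=\int_0^T\|F\|_{r-\frac12}^2\,\mu^{-2N}\,\dd t.
\end{align*}

\begin{proposition}\label{p:lin}
There exist $\rho_0,\beta,N_0$ such that the following holds for $N\ge N_0$ and $\nu$ small. Let $B$ be admissible and $F\in\Sc$. The problem $Lf=F$, $f|_{t=0}=0$, with either $f|_{b=0}=0$ or $\pa_bf|_{b=0}=0$, has a solution $f\in\Sc$. For $r\in\{0,1\}$, it satisfies $\tn f_r\lesssim[F]_r$.
\end{proposition}

We write
\[
h=\sY f,\qquad q=\sD f,\qquad G=tF,\qquad\text{so that}\qquad q-\sY h=G.
\]
At the wall, $B^1=YB^2=0$. Hence $f=q=0$ there in the Dirichlet case, and $h=0$ there in the Neumann case. In both cases \eqref{skew} applies to the pairs $(f,h)$ and $(q,h)$.

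\subsection{Existence of a smooth solution}

This follows by regularization, as in \cite{KN}. The Taylor series of $f$ at $t=0$ is determined by the equation, and its coefficients vanish for $b\le b_0$. By Borel's lemma we may assume that $F$ is flat at $t=0$. We then solve the uniformly parabolic problem for $L-\epsilon\Delta$.

The fields $\pa_t,\pa_a,e_2$ preserve the boundary conditions, and $D$ is a combination of them with smooth bounded coefficients. Their commutators with $Y$ are combinations of $Y,\pa_a,e_2$, because $B^2\ge\frac12$ near the wall. Their commutators with $\nabla$ are combinations of $\pa_a,\pa_b$. Let $\|\cdot\|_{(l)}$ be the $L^2(e^{2b})$ norm of all derivatives of order at most $l$ along these fields. For fixed $\nu$, integration by parts gives
\[
\frac{\dd}{\dd t}\|f\|_{(l)}^2+\nu\|Yf\|_{(l)}^2+\epsilon\|\nabla f\|_{(l)}^2\le C_l\Big(\|f\|_{(l)}^2+\|Yf\|_{(l-1)}^2+\epsilon\|\nabla f\|_{(l-1)}^2+\|F\|_{(l)}^2\Big).
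\]
By induction on $l$, these norms are bounded uniformly in $\epsilon$. Normal derivatives near the wall are then obtained from the equation. Letting $\epsilon\to0$ gives $f\in\Sc$.

In the next two subsections we assume that all sums over $j$ converge. This is justified in Section \ref{s:conv}.

\subsection{Estimate for $\sD f$}\label{s:D}

Let $\Theta=\|f\|_r+\|h\|_r+\|G\|_{r-1}$. We claim that, at each time,
\begin{equation}\label{Dest}
\|q\|_{r-1}+\|\sY h\|_{r-1}+\|\sD h\|_{r-2}\lesssim\Theta.
\end{equation}
By \eqref{der}, any function $f'$ satisfies $\|\sD f'\|_{r'-2}\lesssim\|f'\|_{r'}+\|\sY f'\|_{r'-2}$. We apply this to $f$, use the equation, and then apply it to $h$. This gives successively
\[
\|q\|_{r-2}\lesssim\Theta,\qquad\|\sY h\|_{r-2}\lesssim\Theta,\qquad\|\sD h\|_{r-2}\lesssim\Theta.
\]
Next, $[\sD,\sY]=\frac12\sY+\mu(tLB)\cdot\nabla$ and $|tLB|_*\le C$. Hence
\[
\|\sY q\|_{r-2}\lesssim\Theta,\qquad\|\sD q\|_{r-3}\lesssim\|q\|_{r-1}+\Theta.
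\]
With \eqref{star} and \eqref{SR}, we deduce that
\[
\|\J\sY h-\sY_\sharp\J h\|_{r-1}\lesssim\Theta,\qquad\|\sY_\sharp\J q\|_{r-2}\lesssim\|q\|_{r-1}+\Theta.
\]
We now test the equation against $q$ and use \eqref{skew}:
\[
\|q\|_{r-1}^2=\ip{\J q}{\J G+\J\sY h}_{r-1}\le C_\beta\Theta\|q\|_{r-1}+\|\sY_\sharp\J q\|_{r-2}\|h\|_r\lesssim\Theta\|q\|_{r-1}+\Theta^2.
\]
Thus $\|q\|_{r-1}\lesssim\Theta$. Since $\sY h=q-G$, this proves \eqref{Dest}.

\subsection{Energy estimate}\label{s:E}

We test the equation against $f$ in $\ip\cdot\cdot_r$, and start with the transport term. We have $|\sD g|\le Ct$, and $\sD$ is tangent to the wall. By \eqref{der}, the commutator in \eqref{JD} contributes at most
\[
C\rho\mu^2\|\nabla f\|_{r-\frac32}\|f\|_{r+\frac12}\le C\big(\mu\|h\|_r+\mu^2\|f\|_{r+\frac12}\big)\|f\|_{r+\frac12}.
\]
As $\mu^2\le t$, we obtain
\begin{equation}\label{E1}
\ip{\J q}{\J f}_r\ge\tfrac12e_0\|f\|_r^2+(\beta-C)\,t\|f\|_{r+\frac12}^2-\tfrac18\|h\|_r^2.
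\end{equation}

For the diffusion term, \eqref{star} and \eqref{skew} give
\[
-\ip{\J\sY h}{\J f}_r\ge\ip{\J h}{\sY_\sharp\J f}_r-\mu\ip{S\J\sD h}{\J f}_r-\ip{\Rem h}{\J f}_r-C\mu\Theta^2.
\]
Here $\sY_\sharp\J f=\J h-\mu S\J q-\Rem f$. By \eqref{SR} and \eqref{Dest},
\begin{equation}\label{E2}
-\ip{\J\sY h}{\J f}_r\ge(1-C\rho)\|h\|_r^2-\mu\ip{S\J\sD h}{\J f}_r-C_\beta\mu\Theta^2-C_\beta\Theta\|f\|_r.
\end{equation}

The term containing $\sD h$ requires an integration by parts along $\sD$. Let $I=\mu\ip{S\J h}{\J f}_r$. When $\sD$ falls on $\mu$, $\vartheta$, $g$ or the weights, it produces a factor of size at most $C_\beta(j+1)$. This is compensated by the factor $1/j$ in $S$. The commutators \eqref{JD} are bounded using $\mu\|\nabla f\|_{r-2}+\mu\|\nabla h\|_{r-2}\lesssim\Theta$. What remains is
\[
|\ip{S\J h}{\J q}_r|\le\|S\J h\|_{r+1}\|q\|_{r-1}\lesssim\Theta^2.
\]
Therefore
\begin{equation}\label{E3}
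|\mu\ip{S\J\sD h}{\J f}_r-e_0I|\lesssim\mu\Theta^2.
\end{equation}
Finally, $|\ip{\J G}{\J f}_r|\le t\|f\|_{r+1/2}^2+Ct\|F\|_{r-1/2}^2$.

We now fix $\rho_0$ so that $C\rho_0\le\frac18$ in \eqref{E2}, and $\beta$ so that $\beta-C\ge2$ in \eqref{E1}. For small $\nu$, we arrive at
\begin{equation}\label{E4}
e_0\big(\tfrac12\|f\|_r^2-I\big)+t\|f\|_{r+\frac12}^2+\tfrac12\|h\|_r^2\le C_\beta\|f\|_r^2+C_\beta t\|F\|_{r-\frac12}^2.
\end{equation}
We integrate this against $t^{-N-1}\dd t$. The first term yields
\[
T^{-N}\big(\tfrac12\|f\|_r^2-I\big)\big|_{t=T}+N\int_0^T\big(\tfrac12\|f\|_r^2-I\big)\,t^{-N-1}\dd t,
\]
and $|I|\le\frac14\|f\|_r^2+C\mu^2\|h\|_{r-1}^2$. To control the value of $h$ at $t=T$, note that \eqref{der} gives
\[
e_0\|h\|_{r-1}^2\le2\|e_0h\|_{r-2}\|h\|_r+C\|h\|_r^2\lesssim\|h\|_r^2.
\]
Hence $T^{-N}\|h(T)\|_{r-1}^2\lesssim\int_0^T\|h\|_r^2\,t^{-N-1}\dd t$. For $N\ge4C_\beta+4$ and $\nu$ small, all the unwanted terms are absorbed. Together with \eqref{Dest}, this proves $\tn f_r\lesssim[F]_r$.

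\subsection{Convergence of the sums}\label{s:conv}

We may assume that $[F]_r<\infty$. Let $(\kappa_j)$ be a non-increasing sequence in $[0,1]$, and insert the factor $\kappa_j^2$ in all sums over $j$. Call a norm \emph{shifted} if $\kappa_{j+1}$ is used in place of $\kappa_j$.

Multiplication by a coefficient remains bounded, since it does not raise the order of derivatives. The bounds \eqref{der} hold with $e_if$, $\nabla f$ and $\sY f$ in shifted norms. The operator $S$ and the Leibniz remainders lower the order by at least one. So \eqref{JD} and \eqref{SR} hold with $\nabla f$, $H$ and $\sY f$ in shifted norms on their right-hand sides.

It follows that Section \ref{s:D} is valid with $\Theta$ unshifted, $\sD q$ in a twice shifted norm, and all the other estimated quantities in shifted norms. Section \ref{s:E} is then valid as well, with $\|h\|_{r-1}$ shifted and with constants independent of $\kappa$. There is one exception: the bound on $\ip{S\J h}{\J q}_r$ needs
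\begin{equation}\label{kap}
\kappa_j^2\le C\kappa_{j-1}\kappa_{j+1}.
\end{equation}

We argue in two steps. First take $\kappa_j=1$ for $j\le J$ and $\kappa_j=0$ for $j>J$. All sums are then finite. In place of \eqref{E3} we use
\[
|\mu\ip{S\J\sD h}{\J f}_r|\le C\mu\|\sD h\|_{r-2}\|f\|_{r+1}\lesssim\mu(J+1)\Theta\|f\|_r.
\]
We obtain \eqref{E4} without $I$, and with an extra term $C_\beta\nu t(J+1)^2\|f\|_r^2$ on the right. If $C_\beta\nu T$ is small, Gronwall's lemma bounds the truncated version of $\tn f_r^2$ by $C_\beta e^{(J+1)^2}[F]_r^2$, for every $J$.

Next take $\kappa_j=\exp(-(j-J)_+^2)$. By the first step, all sums converge, even with additional powers of $j$. Moreover \eqref{kap} holds with $C=e^2$. The estimate of Section \ref{s:E} is therefore valid uniformly in $J$. Letting $J\to\infty$ completes the proof of Proposition \ref{p:lin}.\qed

\section{Nonlinear estimates}\label{s:non}

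We fix $N\ge\max(N_0,2k+10)$. From now on, implied constants may depend on $N$. The iteration will decrease the radius slightly at each step. This allows for the change of metric, and it converts the norm $\tn\cdot_0$ into pointwise bounds.

\begin{lemma}\label{l:sob}
Let $0<\delta\le1$, and let $(\rho',g')$ satisfy $\rho'|\cdot|_{g'}\le e^{-\delta}\rho|\cdot|_g$ on covectors. There is an absolute constant $c$ such that, with $|\cdot|_*$ computed from $(\rho',g')$,
\[
\sum_{l\le10,\ i\le1}|E^l\pa_b^if|_*\lesssim\delta^{-c}\mu^{N-2}e^{-b}\,\tn f_0.
\]
\end{lemma}

\begin{proof}
Apply \eqref{der} twice, using $\sY\pa_b=\pa_b\sY-\mu\pa_bB\cdot\nabla$. This shows that $\mu^2\|\pa_b^if\|_{-4}$, for $i\le2$, is bounded by $\tn f_0$ in $L^2(\mu^{-2N}\dd t/t)$.

Every point lies in a box of the domain, of side comparable to $\delta$ in the variables $(\sigma,a,b)$, on which $\rho|\cdot|_g$ varies by a factor at most $e^{\delta/4}$. On this box we use
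\[
\sup|H|\lesssim\delta^{-3/2}\sum_{i_0,i_1,i_2\le1}\|e_0^{i_0}e_1^{i_1}\pa_b^{i_2}H\|_{L^2}.
\]
We take $H=E^j\pa_b^if$ with $i\le1$, freeze the metric at the given point, and note that $\pa_bE^j=\varphi^{-1}E^j\varphi\pa_b$. This yields
\[
M_j|E^j\pa_b^if|_g\lesssim\delta^{-3/2}(j+1)^8e^{\delta j/4}\mu^{N-2}e^{-b}\tn f_0.
\]
The gain $e^{-\delta j}$ absorbs $e^{\delta j/4}$ and any fixed power of $j$, at the cost of a power of $\delta^{-1}$.
\end{proof}

Set $W^{(0)}=W^\app$. Given $W^{(n)}$, let $L_n,Y_n,g_n$ be associated with $B^{(n)}$, and define
\[
F_n=\Phi(W^{(n)})-L_nW^{(n)},\qquad L_nV_n=F_n,\qquad W^{(n+1)}=W^{(n)}+V_n.
\]
The increment $V_n$ has zero initial data and satisfies the boundary conditions in \eqref{BC}. At step $n$, norms are computed with $g_n$ and with a radius $\varrho_n$, where
\[
\varrho_0=\rho_0e^{-\beta t},\qquad\varrho_{n+1}=\exp(-2^{1-n})\,\varrho_n.
\]
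We write $F_n=(F_n^B,F_n')$ and $V_n=(V_n^B,V_n')$, where the prime denotes the components $(m,p,u)$. Let
\[
R_n=\nu^{1/4}[F_n^B]_1+[F_n']_0.
\]

\begin{proposition}\label{p:it}
If $\nu$ is small, then for every $n$ the field $B^{(n)}$ is admissible, $F_n\in\Sc$, and
\[
\NN(W^{(n)}-W^\app)\le\mu^2e^{-b},\qquad R_n\le\nu^{2+n/8}.
\]
\end{proposition}

\begin{proof}
The residual $F_0$ has compact support and satisfies $|F_0|_*\lesssim\nu\mu^{2N}$. Hence $R_0\lesssim\nu^{1+N/2}$, which settles the case $n=0$. Assume that the statement holds up to step $n$, and that the norms $\varrho_i|\cdot|_{g_i}$ decrease with $i\le n$. Proposition \ref{p:lin} gives $V_n\in\Sc$ and
\begin{equation}\label{Vn}
\nu^{1/4}\tn{V_n^B}_1+\tn{V_n'}_0\lesssim R_n.
\end{equation}

\emph{Control of the new coefficients.}
We apply Lemma \ref{l:sob} with $\delta=2^{-n}$. If $\nu$ is small, then $2^{cn}\nu^{n/8}\le4^{-n}$, and so
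\begin{equation}\label{inc}
\sum_{l\le10,\ i\le1}|E^l\pa_b^iV_n|_*\lesssim\nu\,4^{-n}\mu^{N-2}e^{-b}
\end{equation}
for any pair $(\rho',g')$ allowed in that lemma. Summing the increments, we see that $B^{(n+1)}$ satisfies \eqref{low}. Hence $g_{n+1}$ is defined, and $|g_{n+1}-g_n|\lesssim\nu4^{-n}$ by \eqref{Lip}. This implies
\[
\varrho_{n+1}|\cdot|_{g_{n+1}}\le\exp(-2^{-n})\,\varrho_n|\cdot|_{g_n}.
\]
Thus \eqref{inc} holds in the norm of step $n+1$, as do the bounds on the earlier increments. With $w=W^{(n+1)}-W^\app$, we get
\begin{equation}\label{w}
\sum_{l\le10,\ i\le1}|E^l\pa_b^iw|_*\lesssim\mu^{N-2}e^{-b}.
\end{equation}

It remains to bound $\pa_b^2w$. For $b\ge b_0$ we write $\pa_b=\varphi^{-1}e_2$. For $b\le b_0$, the function $W^\app$ is constant and $L_nw=\Phi(W^{(n)})$. With $B=B^{(n)}$, this reads
\begin{equation}\label{bb}
(B^2)^2\pa_b^2w=\mu^{-2}\big(e_0w-t\Phi(W^{(n)})\big)-2B^1B^2\pa_a\pa_bw-(B^1)^2\pa_a^2w.
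\end{equation}
In this region, $\Phi(W^{(n)})$ is a polynomial without constant term in $W^{(n)}-W^\app$ and its gradient. Both satisfy bounds of the form \eqref{w}. We conclude that $\NN(w)\lesssim\mu^{N-4}e^{-b}$, which is less than $\mu^2e^{-b}$ for small $\nu$.

\emph{Control of the new residual.}
We have
\[
F_{n+1}=\Phi(W^{(n+1)})-\Phi(W^{(n)})+\nu\big(B^{(n+1)}\otimes B^{(n+1)}-B^{(n)}\otimes B^{(n)}\big):\nabla^2W^{(n+1)}.
\]
In the equation for $p$ we use
\[
Y_{n+1}p^{(n+1)}-Y_np^{(n)}=V_n^B\cdot\nabla p^{(n+1)}+Y_nV_n^p.
\]
Then $F_{n+1}^B$ is a linear combination of $V_n'$ and $\nu V_n^B$, while $F'_{n+1}$ is a linear combination of
\[
\nu V_n^B,\qquad\nu\nabla V_n^B,\qquad\nu V_n',\qquad\nu Y_nV_n'.
\]
In particular $F_{n+1}\in\Sc$. All coefficients are bounded for $|\cdot|_*$ at step $n+1$, and the norms of step $n+1$ are dominated by those of step $n$. By \eqref{der}, in the latter norms,
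\[
\mu\|\nabla V_n^B\|_{-\frac12}\lesssim\|\mu Y_nV_n^B\|_1+\mu\|V_n^B\|_{\frac32}.
\]
Since $\nu^2\dd t=\nu\mu^2\dd t/t$, we obtain
\[
[F_{n+1}^B]_1\lesssim\tn{V_n'}_0+\nu\tn{V_n^B}_1,\qquad[F_{n+1}']_0\lesssim\nu^{1/2}\big(\tn{V_n^B}_1+\tn{V_n'}_0\big).
\]
Together with \eqref{Vn}, this gives $R_{n+1}\lesssim\nu^{1/4}R_n$, with a constant independent of $n$. The induction closes for small $\nu$.
\end{proof}

\section{Existence}\label{s:ex}

We now prove Theorem \ref{main}. By \eqref{inc} and \eqref{bb}, the sequences $E^j\pa_b^iW^{(n)}$, $i\le2$, converge uniformly for every $j$. The limit $W$ solves \eqref{S}--\eqref{BC}, and $w=W-W^\app$ satisfies \eqref{w}. Differentiating \eqref{bb} in $b$, we find by induction on $i$ that
\[
|E^j\pa_b^iw|\le C_j\,\mu^{N-2-2i}e^{-b},\qquad i\le k+3.
\]
Each derivative $\pa_t=t^{-1}e_0$ costs at most a factor $\mu^{-2}$. Since $N\ge2k+10$, it follows that $|\pa^\alpha w|\lesssim\mu^2e^{-b}$ for $|\alpha|\le k+3$. Lemma \ref{l:red} then provides the solution of \eqref{Lag} and the bound \eqref{close}.

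We turn to Eulerian variables. At the wall, $x=\xi$ and $Y\eta=1$, so that $Y$ points into the domain. As $Y$ is bounded, we may define
\[
\Psi_t(x,y)=\exp(yY)(x,0),\qquad(t,x,y)\in[0,T]\times\overline\Omega,
\]
where the flow is taken at fixed $t$. Since $Yx=0$, the Lagrangian function $x$ takes the value $x$ at the point $\Psi_t(x,y)$. Differentiating this identity with respect to $x$ gives
\[
(\dd\xi\wedge\dd\eta)(\pa_x\Psi_t,\pa_y\Psi_t)=1.
\]
Thus $\Psi_t$ is an area-preserving local diffeomorphism. It is injective, because an orbit issued from the wall cannot return to it. Also $\Psi_0$ is the identity.

Let $(u^P,v^P)$ be the velocity field of the paths $t\mapsto\Psi_t^{-1}(\xi,\eta)$. It is divergence-free, it vanishes at the wall, and $u^P=u\circ\Psi_t$. Under $\Psi_t$, the field $Y$ corresponds to $\pa_y$, and the Lagrangian time derivative corresponds to $\pa_t+u^P\pa_x+v^P\pa_y$. Hence \eqref{P} holds on $[0,T]\times\overline\Omega$.

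If $x$ is a regular value of $x(t,\cdot)$, the orbit issued from $(x,0)$ is a component of a regular level set, with only one endpoint. It therefore leaves every compact set, and \eqref{match} follows from \eqref{close}. The critical points of $x(t,\cdot)$ form a compact set, by \eqref{close}. The critical values have measure zero, by Sard's theorem.\qed

\section{The solution after separation}\label{s:after}

We finally prove Theorem \ref{after}. For $T$ close to $T_0$, the set $\{\pa_yu_0=0,\ T\pa_xu_0\le-1\}$ lies in a small neighbourhood of $z_0$. This gives \eqref{H}. By \eqref{close}, all critical points of $x(t,\cdot)$ for $t\le T$ lie in a small space-time neighbourhood of $(T_0,z_0)$.

\textbf{Critical points.}
In this neighbourhood $\pa_\eta^2x\ne0$. The Morse lemma with parameters gives a coordinate $\zeta$, replacing $\eta$, such that
\[
x=H(t,\xi)\pm\zeta^2,\qquad H=\xi+t\bar u(\xi)+O(\nu)\ \text{ in }C^4.
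\]
In particular $\pa_\xi^3H>0$ and $\pa_t\pa_\xi H<0$. The function $\min_\xi\pa_\xi H$ is thus strictly decreasing in $t$. It vanishes at a time $T_*=T_0+O(\nu)$, where the minimum is attained at a point $\xi_*$. With $\tau=t-T_*$, there are $\alpha_1,\alpha_2>0$ such that
\begin{equation}\label{cusp}
\pa_\xi H=-\alpha_1\tau+\alpha_2(\xi-\xi_*)^2+O\big(\tau^2+|\tau||\xi-\xi_*|+|\xi-\xi_*|^3\big).
\end{equation}
There is no critical point for $\tau<0$, and exactly one, $z_*$, for $\tau=0$. For $\tau>0$ there are exactly two, a saddle and an extremum, located at $\xi=\xi_*\pm\sqrt{\alpha_1\tau/\alpha_2}+O(\tau)$.

We shall use two facts about the orbits of $Y$. As $x-\xi$ is bounded, closed orbits and homoclinic loops are contractible, and so enclose an extremum of $x$. As $Y\eta\ge\frac12$ for large $\eta$, no backward orbit goes to infinity.

\textbf{Before $T_*$.}
All values of $x$ are regular, so \eqref{match} holds everywhere. Every backward orbit reaches the wall, so $\Psi_t$ is onto. The zero $z_*$ of $Y$ is not in the range of $\Psi_{T_*}$. By continuity of $\Psi$, the height of the particle $z_*$ tends to infinity as $t\uparrow T_*$.

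The function $Yu=\pa_\eta u_0+O(\nu)$ vanishes at $(T_*,z_*)$, and its $\eta$-derivative does not. For $t<T_*$ close to $T_*$, it therefore vanishes at a point within distance $O(|\tau|)$ of $z_*$. At this point $\pa_yu^P=0$, so that $\nabla u=\pa_xu^P\,\nabla x$. Since $|\nabla x|\lesssim|\tau|$ and $|\nabla u|\gtrsim1$ there, we obtain (i).

\textbf{After $T_*$.}
Let $x_s(t)$ be the value of $x$ at the saddle. As $\nabla x=0$ there, $x_s'(t)$ is the value of $u$ at the saddle. By the normal form, two separatrices join in a small loop around the extremum.

The other two separatrices cannot form a second loop. Indeed, $x$ would then have another extremum, either inside the second loop or between the two loops. So the remaining incoming separatrix starts at the wall, at $\xi=x_s(t)$, and the remaining outgoing one goes to infinity. For $x\ne x_s(t)$, the orbit issued from $(x,0)$ cannot approach a critical point, since the extremum is isolated in its level set. It therefore goes to infinity. This proves (ii).

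A closed orbit outside the loop would enclose the loop, and would then cross the outgoing separatrix. There is thus no such orbit. The complement of the range of $\Psi_t$ consists of the closed region bounded by the loop, together with the outgoing separatrix. Up to a continuous positive Jacobian, its area is
\[
2\int|H(t,\xi)-x_s(t)|^{1/2}\,\dd\xi,
\]
where $\xi$ runs over the projection of the loop. Rescaling $\xi-\xi_*$ by $\sqrt\tau$ in \eqref{cusp} gives the equivalent $c_2\tau^{5/4}$, which is (iv).

Finally, the eigenvalues of $Y$ at the saddle are $\pm\lambda(t)$, where $\lambda^2=|\pa_\xi^2H\,\pa_\eta^2x|\sim c_1^2\tau^{1/2}$. In Morse coordinates $z=(z_1,z_2)$ near the saddle,
\[
x-x_s=z_1z_2,\qquad Y=\pm(\lambda+O(|z|))(z_1\pa_{z_1}-z_2\pa_{z_2}).
\]
A passage near the saddle thus increases $y$ by $\lambda^{-1}\log(1/|x-x_s|)+O(1)$, and the integral of $|u-x_s'|$ over this passage is $O(1)$. On one side of $x_s$, the orbit goes directly from the incoming to the outgoing separatrix. On the other side it follows the loop, and passes the saddle twice. The rest of the orbit contributes $O(1)$, by the exponential decay in \eqref{close}. This proves (iii).\qed

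\end{document}
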